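\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb,amsthm,mathrsfs,a4wide,hyperref}

\newtheorem{defn}{Definition}[section]
\newtheorem{lemma}[defn]{Lemma}
\newtheorem{prop}[defn]{Proposition}
\newtheorem{theo}[defn]{Theorem}
\newtheorem{mtheorem}{Theorem}
\renewcommand{\themtheorem}{\Alph{mtheorem}}
\newtheorem{mcoro}[mtheorem]{Corollary}

\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Rm}{Rm}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\Id}{Id}
\newcommand{\R}{\mathrm{R}}
\newcommand{\Li}{\mathscr{L}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cW}{\mathcal{W}}
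\numberwithin{equation}{section}

\begin{document}
\title[Ricci flows coming out of metric cones]{Non self-similarity and classification of Ricci flows coming out of metric cones}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Deruelle, Ozuch and Schulze attach to each unstable asymptotically conical expanding gradient Ricci soliton a finite dimensional family of Ricci flows starting from its asymptotic cone. We prove their conjecture that no nontrivial member of this family is self-similar, and we show that two members are isometric only if they differ by an isometry of the soliton. If the soliton is nondegenerate, we prove that the family contains, up to scaling, every flow which leaves the cone with scale-invariant bounds and is modelled on the soliton. The proofs rest on a relative entropy which is monotone along all flows with such bounds. It also shows that these flows have a unique blow-up at the initial time, which is a gradient expander, and that expanding solitons asymptotic to a smooth cone are gradient.
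\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Background}
An expanding Ricci soliton, or \emph{expander}, is a complete Riemannian manifold $(M^n,g)$ with a vector field $X$ such that
\begin{equation*}
\Ric(g)+\frac g2=\frac12\Li_Xg.
\end{equation*}
It is gradient if $X=\nabla f$. If $\varphi_t$ is the flow of $-X/t$ with $\varphi_1=\Id$, then $t\varphi_t^*g$ is a Ricci flow. For an asymptotically conical gradient expander this flow starts from a cone. Under suitable sign conditions on the curvature, flows starting from a cone are all of this form, by Schulze and Simon \cite{SS} and Chan, Lee and Peachey \cite{CLP}.

Deruelle, Ozuch and Schulze \cite{DOS} showed that this fails in general. Let $(M,g_0,\nabla f_0)$ be an asymptotically conical gradient expander, and let $E_+$ be the sum of the positive eigenspaces of
\begin{equation*}
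L:=\Delta_{g_0}+\nabla_{\nabla f_0}+2\Rm(g_0)\ast\qquad\text{on } L^2(S^2T^*M,e^{f_0}d\mu_{g_0}).
\end{equation*}
The expander is \emph{unstable} if $E_+\neq\{0\}$, which does occur \cite[Section 8]{DOS}. It is \emph{nondegenerate} if $\ker L=\{0\}$. For small $a\in E_+$, they construct a Ricci flow $(g_a(t))_{t\in(0,1]}$ coming out of the asymptotic cone of $g_0$, which is not a gradient expander if $a\neq0$. Their main theorem leaves three points open.
\begin{itemize}
\item Non-gradient expanders are excluded from the family only if $g_0$ is nondegenerate, or if the size of $a$ is allowed to depend on the soliton vector field. They conjecture that neither restriction is needed \cite[Section 6]{DOS}.
\item The flows are distinguished only up to diffeomorphisms which preserve the zero set of $\nabla f_0$.
\item It is not known whether other flows modelled on $g_0$ come out of the cone.
\end{itemize}

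\subsection{Main results}
Throughout, $n\geq3$, and $\cC=(0,\infty)\times\Sigma$ is a cone over a closed, possibly disconnected, smooth Riemannian manifold. We write $g_c=dr^2+r^2g_\Sigma$ and $X_c=\frac12r\partial_r$.

\begin{defn}\label{def-conical}
A complete Ricci flow $(M^n,g(t))$ on a connected manifold, with $t\in(0,T]$ or $t\in(0,\infty)$, is \emph{conical} if $\cC$ is identified with the complement of a compact subset of $M$, the function $r$ extended by zero is continuous and proper on $M$, and for some $A>0$:
\begin{enumerate}
\item[(C1)] $g(t)\to g_c$ locally smoothly on $\cC$ as $t\to0$;
\item[(C2)] $|\Rm(g(t))|\leq A(t+r^2)^{-1}$;
\item[(C3)] $\diam_{g(t)}\{r\leq\sqrt t\}\leq A\sqrt t$.
\end{enumerate}
A gradient expander is a \emph{tangent expander} of the flow if it is the pointed Cheeger--Gromov limit of $(M,t_i^{-1}g(t_i),x_i)$ for some $t_i\to0$ and some $x_i$ with $r(x_i)\leq\sqrt{t_i}$.
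\end{defn}

Our main result is the following. The function $\cW(t)$ in item (3) is the relative entropy of Theorem \ref{thm-B}.

\begin{mtheorem}\label{thm-A}
Let $(M^n,g_0,\nabla f_0)$ be an unstable asymptotically conical gradient expander, and let $g_a$, for $a\in E_+$ with $\|a\|<\varepsilon(n,g_0)$, be the flows of \cite{DOS}. They are conical with tangent expander $g_0$, and the following assertions hold.
\begin{enumerate}
\item\label{A1} If $a\neq0$, then no metric $g_a(t)$ is homothetic to an expander, gradient or not, and $g_a(t_1)$ and $g_a(t_2)$ are not homothetic for $t_1\neq t_2$.
\item\label{A2} A diffeomorphism $\varphi$ of $M$ satisfies $g_b(1)=\varphi^*g_a(1)$ if and only if $\varphi^*g_0=g_0$ and $b=\varphi^*a$. In this case $\varphi^*f_0=f_0$ and $g_b(t)=\varphi^*g_a(t)$ for all $t$.
\item\label{A3} For any conical flow $g(t)$ with tangent expander $g_0$, the following are equivalent:
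\begin{enumerate}
\item for each small $\lambda>0$, the flow $(\lambda^{-1}g(\lambda t))_{t\in(0,1]}$ is isometric to some $g_a$;
\item $\cW(t)-\cW(0^+)=O(t^\delta)$ for some $\delta>0$.
\end{enumerate}
If $g_0$ is nondegenerate, both conditions always hold.
\end{enumerate}
\end{mtheorem}

Item \eqref{A1} proves the conjecture of \cite{DOS} and also excludes breathers. Item \eqref{A2} makes no assumption on $\varphi$ and uses one time only. Item \eqref{A3} is the uniqueness statement. All three rest on a theorem which assumes neither a curvature sign nor the existence of a background expander.

\begin{mtheorem}\label{thm-B}
Let $(M^n,g(t))$ be a conical flow.
\begin{enumerate}
\item\label{B1} There are functions $f_t$ on $M$ and a bounded function $\cW(t)$ such that
\begin{equation*}
\frac{d\cW}{dt}=2t^{1-\frac n2}\int_M\Big|\Ric(g(t))+\frac{g(t)}{2t}-\nabla^2f_t\Big|^2e^{f_t}\,d\mu_{g(t)}.
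\end{equation*}
The right-hand side never vanishes, unless $g(t)$ is the flow of a gradient expander.
\item\label{B2} The flow has a tangent expander $g_0$, unique up to isometry and asymptotic to $\cC$. There are diffeomorphisms $\Theta_t$ such that $t^{-1}\Theta_t^*g(t)\to g_0$ as $t\to0$, uniformly on $M$ with all derivatives. An immortal flow also converges in this way as $t\to\infty$, to a possibly different gradient expander.
\item\label{B3} If some $g(t)$ is homothetic to an expander, or if $g(t_1)$ and $g(t_2)$ are homothetic for some $t_1\neq t_2$, then the flow is isometric to the self-similar flow of $g_0$.
\end{enumerate}
\end{mtheorem}

\begin{mcoro}\label{cor-C}
A nondegenerate asymptotically conical gradient expander is the tangent expander of a non self-similar conical flow if and only if it is unstable.
\end{mcoro}

\begin{mcoro}\label{cor-D}
Let $(M^n,g,X)$ be an expander such that, outside a compact set, $M$ is identified with $\{r>R\}\subset\cC$ and
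\begin{equation}\label{eq-ac}
X=X_c,\qquad|\nabla^{g_c,k}(g-g_c)|=O(r^{-2-k})\quad\text{for all }k\geq0.
\end{equation}
Then $X$ is a gradient vector field.
\end{mcoro}

Corollary \ref{cor-D} answers a question of Bamler and Chen \cite[Section 1]{BC}, in every dimension, for smooth links and in the absence of orbifold points. They proved that the gradient property persists along $C^1$ families of such expanders. The case of positive curvature operator is due to Deruelle \cite{Der}.

Two limitations should be noted. Conditions (C2) and (C3) are assumptions. For a degenerate $g_0$, we do not classify the flows whose entropy converges more slowly than every power of $t$.

The integrand of $\cW$ is that of Feldman, Ilmanen and Ni \cite{FIN}. Deruelle and Schulze \cite{DS} defined a relative entropy for two gradient expanders with the same cone, and announced an extension to Type III flows. For mean curvature flow, such an extension is due to Bernstein and Wang \cite{BW}, and L.~Chen \cite{Ch} proved an analogue of item \eqref{A3} of Theorem \ref{thm-A} for generic cones. The heat flow of $r^2/4$ and the tensor $P$ of Lemma \ref{lem-q} appear in \cite{DSS} and \cite{CLP}. Lemma \ref{lem-energy} is a weighted form of Kotschwar's energy method \cite{Ko2}. The convergence argument is that of Simon \cite{Si}, used for closed shrinkers in \cite{SW,CMZ}. Ancient flows asymptotic to closed shrinkers were parametrized by Choi and Lai \cite{CL}, whose use of the harmonic map heat flow we follow, and by Li \cite{Li}.

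\subsection{Outline of paper}
Section \ref{sec-prelim} fixes notation and recalls the construction of \cite{DOS}. Section \ref{sec-decay} contains the main observation: each time slice of a conical flow is a gradient expander up to an error of Gaussian decay, whose square is integrable against the growing weight $e^f$. This leads to the entropy in Section \ref{sec-entropy} and to a \L ojasiewicz inequality in Section \ref{sec-loj}. Section \ref{sec-conv} proves convergence at the initial time, and Section \ref{sec-proofs} completes the proofs.

\section{Preliminaries}\label{sec-prelim}

We write $\Delta_f=\Delta+\nabla_{\nabla f}$, $\dv_f=e^{-f}\dv e^f$ and $\tau=\log t$. We often use that a complete Ricci flow with bounded curvature on a compact time interval is determined by its initial metric \cite{CZ} and by its final metric \cite{Ko1}.

\subsection{Asymptotically conical expanding gradient Ricci solitons}\label{sec-ac}
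A gradient expander $(M,g_0,X_0=\nabla f_0)$ is asymptotically conical if $|\nabla^k\Rm|=O(d(x_0,\cdot)^{-2-k})$ for all $k$. It then satisfies \eqref{eq-ac} for some cone, by \cite[Section 3.1]{CDS}; see \cite[Theorem 2.1]{DOS}. We normalize $f_0$ by $|\nabla f_0|^2+\R=f_0-\frac n2$. As $\Delta f_0=\R+\frac n2>0$, we have
\begin{equation}\label{eq-f0}
f_0>0,\qquad|\nabla f_0|^2\leq f_0,\qquad\Delta_{f_0}f_0=f_0,\qquad|f_0-r^2/4|\leq C.
\end{equation}
If $g_0$ is flat, it is the Gaussian expander on $\mathbb R^n$, and $L<0$. Otherwise $f_0$ is the only normalized potential of $g_0$, so all isometries preserve it. Indeed, the difference of two potentials has a parallel gradient. If this is nonzero then $M$ splits off a line, and curvature decay forces flatness.

\subsection{Set-up of the equation}
Let $B(g):=-\Delta_{g,g_0}\Id$ be the DeTurck vector field, where $\Delta_{g,g_0}$ is the tension field. For $G=g_0+h$ set
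\begin{equation*}
\cR(h):=-2\Ric(G)-G+\Li_{X_0+B(G)}G=Lh+Q(h).
\end{equation*}
For $|h|\leq\frac12$ one has $|Q(h)|\leq C(|h|+|\nabla h|+|\nabla^2h|)(|h|+|\nabla h|)$; see \cite[Section 2.3]{DOS}. Let $\pi_+$ be the orthogonal projection onto $E_+$, let $\lambda_+$ be the least positive eigenvalue of $L$, and put $\delta_0=\frac34\lambda_+$. The norm $\|h\|_X$ of \cite[Section 2.4]{DOS} is the sum of three terms: $\sup_\tau e^{-\delta_0\tau}\|h\|_{L^2_{f_0}}$, the $L^2(d\tau)$ norm of $e^{-\delta_0\tau}\|h\|_{H^1_{f_0}}$, and the scale-invariant parabolic $C^{2,1/2}$ norm of $t\varphi_t^*h(\log t)$ with weight $t^{-\delta_0}$.

\begin{theo}[{\cite[Theorem 3.1 and Proposition 4.1]{DOS}}]\label{thm-dos}
If $E_+\neq\{0\}$, there are $\varepsilon,C_0>0$ with the following property. For each $a\in E_+$ with $\|a\|=\|a\|_{L^2_{f_0}}<\varepsilon$, there is exactly one solution $(h_a(\tau))_{\tau\leq0}$ of $\partial_\tau h=\cR(h)$ with $\pi_+h(0)=a$ and $\|h\|_X<C_0\varepsilon$. It satisfies $|\nabla^kh_a|\leq C_k\|a\|e^{\lambda_+\tau}f_0^{k/2}e^{-f_0}$ for all $k$.
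\end{theo}

Let $G_a=g_0+h_a$, and let $\Xi_\tau$ be the flow of $-X_0-B(G_a)$ with $\Xi_0=\Id$. The Ricci flow $g_a$ is given by $g_a(e^\tau)=e^\tau\Xi_\tau^*G_a(\tau)$. For $a=0$ it is $g_0(t)=t\varphi_t^*g_0$.

\subsection{Conical flows}
If $g(t)$ is conical, then so is $\lambda^{-1}g(\lambda t)$ with radial function $r/\sqrt\lambda$, for the same $\cC$ and $A$. We call $\hat g(\tau):=e^{-\tau}g(e^\tau)$, with radial function $e^{-\tau/2}r$, a \emph{slice}. A bound is \emph{uniform} if it depends only on $\cC$, $A$ and the norm in which it is measured. A uniform bound proved for $g(1)$ holds for all slices.

Shi's estimates, in their local form with controlled initial data \cite[Theorem 3.29]{MT} where $t\leq r^2$, give uniformly
\begin{equation}\label{eq-shi}
|\nabla^k\Rm|\leq C_k(t+r^2)^{-1-\frac k2}\ \text{ on }M,\qquad|\nabla^{g_c,k}(g(t)-g_c)|\leq C_ktr^{-2-k}\ \text{ on }\{4r^2\geq t\}.
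\end{equation}
On the latter set $g(t)$ and $g_c$ are uniformly equivalent. By (C3) and volume comparison, slices have uniformly bounded geometry. Integrating in $r$ and using (C3), we also get
\begin{equation}\label{eq-dist}
|d_{g(t)}(x,y)-r(x)|\leq C\sqrt t\qquad\text{if }r(y)\leq\sqrt t.
\end{equation}

\begin{lemma}\label{lem-sol}
If an expander satisfies \eqref{eq-ac}, then $t\varphi_t^*g$ is conical, and $r\circ\varphi_t=r/\sqrt t$.
\end{lemma}
\begin{proof}
The field $X$ is complete, and each orbit meets $\{r=R+1\}$ at most once. The orbits which meet it therefore form a copy of $\cC$ on which $X=X_c$. Their complement is the intersection of the compact sets $M\setminus\{r>s\}$, $s>0$. Conditions (C1)--(C3) follow from \eqref{eq-ac} by scaling.
\end{proof}

\subsection{Function spaces}\label{sec-spaces}
On a manifold with end $\{r\geq2\}$, or on the end alone, let $\cG$ be the Fr\'echet space of tensors for which all the norms
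\begin{equation*}
\|T\|_{\gamma,k}:=\sum_{j\leq k}\sup e^{\gamma r^2/4}|\nabla^jT|,\qquad\gamma\in[0,1),\ k\geq0,
\end{equation*}
are finite. It is stable under multiplication by tensors whose derivatives grow polynomially. On its bounded subsets, the topology is that of local smooth convergence. On such a subset, the usual interpolation inequalities on unit balls give
\begin{equation}\label{eq-interp}
\|T\|_{\gamma,k}\leq C\|T\|_{L^2(d\mu)}^\kappa\qquad\text{for }0<\kappa<1-\gamma.
\end{equation}

Given an asymptotically conical gradient expander, let $H^k$ be the Sobolev space of tensors for the measure $e^{f_0}d\mu_{g_0}$, with norm $\|\cdot\|_k$. Then $\cG\subset H^k$. We need three facts.

\smallskip
(H1) \emph{Multiplication by $X_0$ maps $H^{k+1}$ to $H^k$, and $H^{k+1}\subset H^k$ is compact.} Indeed, multiply $\Delta_{f_0}f_0=f_0$ by $|T|^2$ and integrate by parts. By \eqref{eq-f0}, this gives $\|\sqrt{f_0}\,T\|_0\leq2\|\nabla T\|_0$.

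\smallskip
(H2) \emph{The operator $\cA:=\Delta_{f_0}-\frac12\leq-\frac12$ is self-adjoint with compact resolvent, and $\|T\|_k\simeq\|(-\cA)^{k/2}T\|_0$.} The commutator $[\Delta_{f_0},\nabla]$ is a first order operator whose coefficients are bounded with all derivatives. So the norm equivalence follows from (H1) and integration by parts. Note that $L-\cA$ is bounded on each $H^k$.

\smallskip
(H3) \emph{Let $j>n/2$. Then $\|\phi\ast T\ast T'\|_j\leq C\|T\|_j\|T'\|_j$ if the derivatives of $\phi$ grow polynomially. More generally, let $b(x,T)$ be a smooth bundle map on $\{|T|\leq c\}$ which vanishes to second order at $T=0$ and whose derivatives grow polynomially in $x$. Then for small $T,T'\in H^j$,}
\begin{equation*}
\|b(T)-b(T')\|_j\leq C(\|T\|_j+\|T'\|_j)\|T-T'\|_j.
\end{equation*}
Indeed, the unweighted $W^{j,2}$ norm of $T$ on a unit ball centred at $x$ is at most $Ce^{-2f_0(x)/5}\|T\|_j$. The unweighted estimates on such balls thus gain a factor $e^{-4f_0(x)/5}$. Its square absorbs the weight and all polynomial factors when we sum over a covering.

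\section{Decay in space}\label{sec-decay}

\subsection{Energy estimates}
In this section $g(t)$ is a conical flow defined on $(0,1]$.

\begin{lemma}\label{lem-energy}
Let $U,V,Z$ be smooth tensors on $\{r\geq1\}\times[0,1]$, bounded with all covariant derivatives. Assume that $U$ and $V$ vanish at $t=0$ and that
\begin{equation*}
|(\partial_t-\Delta)U-\dv Z|+|Z|\leq K(|U|+|V|),\qquad|\partial_tV|\leq K(|U|+|\nabla U|+|V|).
\end{equation*}
Then $U(1)$ and $V(1)$ lie in $\cG$ on $\{r\geq2\}$, with bounds depending only on $\cC$, $A$, $K$ and the assumed bounds.
\end{lemma}
\begin{proof}
Fix $\gamma<1$ and choose $\eta>0$ with $(\frac12+\eta)(1+\eta)^2\gamma\leq\frac12$. By \eqref{eq-shi} there is $\Lambda\geq2$ such that $|\nabla r|^2\leq1+\eta$ on $\{r\geq\Lambda\}$. For $s,R>0$ put
\begin{equation*}
d=\min\{(r-\Lambda)_+,R\},\qquad\vartheta=\frac{\gamma d^2}{2(t+s)}-r.
\end{equation*}
Then $\partial_t\vartheta\leq0$ and $\partial_t\vartheta+(\frac12+\eta)|\nabla\vartheta|^2\leq C$. Here and below $C$ is independent of $s$ and $R$. Let $\chi(r)$ vanish near $r=1$ and equal $1$ for $r\geq\frac32$, and set $I(t)=\int\chi^2e^\vartheta(|U|^2+|V|^2)\,d\mu_{g(t)}$. We may integrate by parts because of the factor $e^{-r}$. The terms containing $\nabla\chi$ are bounded, as $d=0$ on their support. Hence
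\begin{equation*}
\begin{split}
I'\leq C+\int\chi^2e^\vartheta\Big(&\partial_t\vartheta|U|^2-2|\nabla U|^2+2|\nabla\vartheta||U||\nabla U|\\
&+C(|U|+|V|)\big(|\nabla U|+|\nabla\vartheta||U|+|U|+|V|\big)\Big)d\mu.
\end{split}
\end{equation*}
By Young's inequality the bracket is at most
\begin{equation*}
\big(\partial_t\vartheta+(\tfrac12+\eta)|\nabla\vartheta|^2\big)|U|^2+C(|U|^2+|V|^2).
\end{equation*}
So $I'\leq CI+C$, and $I(0)=0$ gives $I(1)\leq C$. Let $s\to0$ and $R\to\infty$, and interpolate on unit balls with the bounds on higher derivatives. Since $\gamma<1$ is arbitrary, the lemma follows.
\end{proof}

\begin{prop}\label{prop-two}
If $g(t)$ and $g'(t)$ are conical flows with the same $\cC$ and $A$, then $g(1)-g'(1)$ is uniformly bounded in $\cG$ on $\{r\geq2\}$.
\end{prop}
\begin{proof}
Following \cite{Ko2}, take $U=\Rm-\Rm'$, $V=(g-g',\nabla-\nabla')$ and $Z^i=g^{ij}\nabla_j\Rm'-g'^{ij}\nabla'_j\Rm'$. Subtracting the evolution equations of the curvatures, metrics and connections, and using \eqref{eq-shi}, gives the hypotheses of Lemma \ref{lem-energy}.
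\end{proof}

\subsection{The potential function of a slice}
For a metric $g$ and a function $f$ define
\begin{equation*}
S(g,f):=\Ric(g)+\frac g2-\nabla^2f,\qquad\cE(g,f):=2\Delta f+|\nabla f|^2-\R-f-\frac n2.
\end{equation*}
Both vanish exactly on normalized gradient expanders. The contracted Bianchi identity gives
\begin{equation}\label{eq-bianchi}
\dv_fS=-\tfrac12\nabla\cE,
\end{equation}
and for $v=f'-f$ we have
\begin{equation}\label{eq-diff}
\cE(g,f')-\cE(g,f)=2\Delta v+\langle\nabla(f+f'),\nabla v\rangle-v.
\end{equation}
Let $\bar X=\chi(r)X_c$, with $\chi$ as in the proof of Lemma \ref{lem-energy}.

\begin{lemma}\label{lem-q}
There is a unique solution of $\partial_tq=\Delta q$ on $M\times(0,1]$ such that $t^{-1}|q-r^2/4|$ is bounded, and this bound is uniform. At $t=1$, the quantities
\begin{equation*}
S(g,q),\qquad\cE(g,q),\qquad\nabla q-\bar X,\qquad q-|\bar X|^2-\R-\tfrac n2
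\end{equation*}
are uniformly bounded in $\cG$.
\end{lemma}
\begin{proof}
Let $q^\circ=\frac14r^2\chi(r^2/t)$. By \eqref{eq-shi}, $|\nabla^k(\partial_t-\Delta)q^\circ|\leq C_kt^{-k/2}$. Solve the heat equation from time $s>0$ with data $q^\circ(s)$, at bounded distance from $q^\circ$. The maximum principle bounds this distance by $Ct$. Letting $s\to0$ gives $q$. Uniqueness follows from the maximum principle on $[s,1]$ as $s\to0$. Parabolic estimates give $|\nabla^k(q-q^\circ)|\leq C_kt^{1-k/2}$. They also show that $q-q^\circ$ is smooth up to $t=0$ on $\{r\geq1\}$, with uniformly bounded derivatives there.

Along the Ricci flow, $\nabla^2q$ and $t\Ric+\frac g2$ both solve the Lichnerowicz heat equation. Hence so does
\begin{equation*}
P:=t\Ric+\frac g2-\nabla^2q,
\end{equation*}
which vanishes on $\cC$ at $t=0$. Lemma \ref{lem-energy} with $U=P$ and $V=Z=0$, together with scaling, yields
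\begin{equation}\label{eq-P}
|\nabla^kP|\leq C_{\gamma,k}\,t^{-k/2}e^{-\gamma r^2/4t}\qquad\text{for all }\gamma<1.
\end{equation}
Set $D:=|\nabla q|^2+t^2\R+\frac n2t-q$. The Bianchi and Bochner identities give
\begin{equation*}
\begin{split}
\partial_t(\nabla q)&=\nabla\Delta q+2\Ric(\nabla q)=\nabla\tr P-2\dv P,\\
\nabla D&=2t(\nabla\tr P-\dv P)-2P(\nabla q),\\
(\partial_t-\Delta)D&=2\langle P,P+2\nabla^2q\rangle.
\end{split}
\end{equation*}
At $t=0$ we have $\nabla q=X_c$ and $D=0$ on $\cC$. Integrating in time on $\{r\geq1\}$ and using \eqref{eq-P}, we find that $\nabla q-\bar X$ and $D$ are uniformly bounded in $\cG$ at $t=1$. Finally, $S(g,q)=P$ and $\cE(g,q)=D-2\tr P$ at $t=1$.
\end{proof}

\begin{lemma}\label{lem-lin}
Let $g$ differ from a slice by an element of $\cG$. Let $V-\bar X$ be bounded with all derivatives, and let $c\geq c_0>0$ be a bounded function. If $v$ is bounded and $\Delta v+V\cdot v-cv=\phi$, then $\|v\|_{\gamma,0}\leq C\|\phi\|_{\gamma,0}$ for $\gamma\in[0,1)$. If $c$ is constant, then $\|v\|_{\gamma,k}\leq C\|\phi\|_{\gamma',k}$ for $\gamma<\gamma'<1$.
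\end{lemma}
\begin{proof}
Let $\rho\geq1$ be smooth and equal to $r$ on the end. Then $(\Delta+V)\log\rho\leq C$. Evaluating at a maximum of $\pm v-s\log\rho$ and letting $s\to0$ gives $c_0\sup|v|\leq\sup|\phi|$. For $\gamma>0$, the function $b=e^{-\gamma r^2/4}$ satisfies
\begin{equation*}
(\Delta+V)b=\big(-\tfrac14\gamma(1-\gamma)r^2+O(r)\big)b\leq-b
\end{equation*}
outside a compact set. Apply the same argument there to $\pm v-C\|\phi\|_{\gamma,0}\,b-s\log\rho$. The derivative bounds are interior elliptic estimates on balls of radius $1/\rho$, which lose only powers of $\rho$.
\end{proof}

\begin{prop}\label{prop-f}
At $t=1$ there is a unique function $f$ with $\cE(g,f)=0$ and $f-q\in\cG$. Moreover $f-q$, $S(g,f)$ and $\nabla f-\bar X$ are uniformly bounded in $\cG$.
\end{prop}
\begin{proof}
Put $\phi=\cE(g,q)$ and $f=q+2\log w$. The equation becomes
\begin{equation*}
4\Delta_qw-2w\log w+\phi w=0.
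\end{equation*}
The constants $\exp(\mp\frac12\sup|\phi|)$ are a subsolution and a supersolution. Solving Dirichlet problems with boundary value $1$ on an exhaustion gives a solution between them. Then $v=w-1$ solves $\Delta_qv-cv=-\phi w/4$, where $c=\frac{w\log w}{2(w-1)}$ lies between two positive constants. Lemma \ref{lem-lin} and interior estimates on balls of radius $1/\rho$ bound $v$ in $\cG$. Uniqueness follows from \eqref{eq-diff} and Lemma \ref{lem-lin}.
\end{proof}

Thus each slice $\hat g(e^{\tau})$, which we continue to index by $\tau$, carries a \emph{potential} $f(\tau)=f_t$. It depends only on the flow and on the function $r$.

\section{A monotone relative entropy}\label{sec-entropy}

Fix a slice of a conical flow with cone $\cC$, and let $p_*=(g_*,f_*)$ be the restriction of its metric and potential to $\{r\geq2\}$. Let $N$ be the union of this end and a compact manifold with boundary. A pair $p=(g,f)$ on $N$ is \emph{admissible} if $p-p_*\in\cG$ on the end. Then $S(p)$ and $\cE(p)$ lie in $\cG$.

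By Proposition \ref{prop-two}, Lemma \ref{lem-q} and Proposition \ref{prop-f}, all slices of conical flows with cone $\cC$ are admissible. For fixed $A$, the differences $p-p_*$ are bounded in $\cG$. For $\xi=(h,u)\in\cG$ define
\begin{equation*}
\alpha_p(\xi):=-\int_N\Big(\langle S(p),h\rangle+\cE(p)\big(u+\tfrac12\tr h\big)\Big)e^f\,d\mu_g,\qquad\sigma(p)^2:=\int_N|S(p)|^2e^f\,d\mu_g.
\end{equation*}
These integrals converge, since each integrand contains two factors in $\cG$.

\begin{lemma}\label{lem-W}
There is a function $\cW$ on admissible pairs, invariant under diffeomorphisms which are the identity on the end, such that
\begin{equation}\label{eq-W}
\cW(p+\xi)-\cW(p)=\int_0^1\alpha_{p+s\xi}(\xi)\,ds.
\end{equation}
\end{lemma}
\begin{proof}
Let $\Omega(p)=(\R+|\nabla f|^2+f+\frac n2-1)e^fd\mu_g$. By Perelman's variation formula \cite[Section 1.1]{Pe}, the first variation of $\int\Omega$ in a compactly supported direction $\xi$ is $\alpha_p(\xi)$. Let $\chi_R$ be a cut-off function with bounded derivatives, equal to $1$ on $\{r\leq R\}$ and to $0$ on $\{r\geq R+1\}$. Put $p_R=\chi_Rp+(1-\chi_R)p_*$ and
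\begin{equation*}
\cW_R(p):=\int_{\{r\leq R'\}}\Omega(p_R)-\int_{\{2\leq r\leq R'\}}\Omega(p_*),
\end{equation*}
which does not depend on $R'\geq R+1$. For $R_2\geq R_1$, the difference $p_{R_2}-p_{R_1}$ is compactly supported in $\{r\geq R_1\}$ and bounded in $\cG$. Along the segment joining these two pairs, $S$ and $\cE$ are bounded in $\cG$. Hence $|\cW_{R_2}(p)-\cW_{R_1}(p)|\leq Ce^{-R_1^2/8}$, and we set $\cW=\lim_{R\to\infty}\cW_R$. Invariance is clear. Formula \eqref{eq-W} follows by dominated convergence from
\begin{equation*}
\cW_R(p+\xi)-\cW_R(p)=\int_0^1\alpha_{p_R+s\chi_R\xi}(\chi_R\xi)\,ds.\qedhere
\end{equation*}
\end{proof}

\begin{lemma}\label{lem-cpt}
Every sequence of slices of a conical flow, with their potentials, has a subsequence which converges in $\cG$ to an admissible pair, after pulling back by diffeomorphisms which are the identity on the end.
\end{lemma}
\begin{proof}
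The slices have uniformly bounded geometry, and the sets $\{r\leq3\}$ have bounded diameter. So a subsequence converges in the Cheeger--Gromov sense, together with the potentials. By \eqref{eq-shi}, the cone coordinates on $\{1\leq r\leq3\}$ also converge along a subsequence. The comparison maps can therefore be modified to be the identity on $\{r\geq2\}$. The convergence is then locally smooth, and the differences are bounded in $\cG$.
\end{proof}

We write $\cW(\tau)$ and $\sigma(\tau)$ for the values on the slice $(\hat g(\tau),f(\tau))$. In the introduction, $\cW$ is regarded as a function of $t$.

\begin{prop}\label{prop-mono}
The function $\cW(\tau)$ is bounded, $\cW'=2\sigma^2$, and $\sigma^2$ is uniformly Lipschitz. Moreover $\partial_\tau f+|\nabla f|^2$ is uniformly bounded in $\cG$.
\end{prop}
\begin{proof}
Boundedness follows from Lemma \ref{lem-cpt}, since $\cW$ is continuous by \eqref{eq-W}. By scaling, it suffices to work near $\tau=0$. Let $\beta_\tau$ be the flow of $\bar X$, and put $p(\tau)=(g,f)=\beta_\tau^*(\hat g(\tau),f(\tau))$. On the end, $\beta_\tau$ is the dilation which matches the radial functions of the two slices. So $\cW(\tau)=\cW(p(\tau))$. We have
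\begin{equation*}
\partial_\tau g=-2\Ric-g+\Li_{\bar X}g=-2S+\Li_Yg,\qquad Y:=\bar X-\nabla f.
\end{equation*}
By Proposition \ref{prop-f}, $Y$ and $\partial_\tau g$ are uniformly bounded in $\cG$. Hence $g$ is Lipschitz in $\tau$ with values in $\cG$. By \eqref{eq-diff} and Lemma \ref{lem-lin}, so is $f$. Any limit of difference quotients of $f$ solves the linearized equation
\begin{equation}\label{eq-fdot}
(2\Delta_f-1)\,\partial_\tau f=-D_g\cE(\partial_\tau g),
\end{equation}
which has only one bounded solution. Thus $p(\tau)$ is $C^1$, with derivative uniformly bounded in $\cG$. This proves the Lipschitz bound. It also proves the last assertion, since the pull-back of $\partial_\tau f(\tau)+|\nabla f(\tau)|^2$ by $\beta_\tau$ is $\partial_\tau f-Y\cdot f$.

Finally $\cE(p)=0$, so $\dv_fS=0$ by \eqref{eq-bianchi}. Integrating by parts,
\begin{equation*}
\cW'=\alpha_p(\partial_\tau p)=\int_M\langle S,2S-\Li_Yg\rangle e^fd\mu_g=2\sigma^2.\qedhere
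\end{equation*}
\end{proof}

\begin{proof}[Proof of item \eqref{B1}, Theorem \ref{thm-B}]
The formula is $\cW'=2\sigma^2$ written in the variable $t$. If $\sigma$ vanishes at one time, the corresponding slice is a gradient expander. By forward and backward uniqueness, $g(t)$ is then the flow of this expander.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor-D}]
By Lemma \ref{lem-sol}, the flow $t\varphi_t^*g$ is conical. The map $\varphi_\lambda$ identifies it with its rescaling by $\lambda$, cone coordinates included. So $\cW$ is constant and $S(g,f)=0$. Thus $Y=X-\nabla f$ is a Killing field, and it lies in $\cG$ by Proposition \ref{prop-f}. Integrating by parts and using $\Ric-\nabla^2f=-g/2$, we get
\begin{equation*}
0=\int_M|\Li_Yg|^2e^fd\mu_g=\int_M\big(2|\nabla Y|^2+|Y|^2+2(\dv_fY)^2\big)e^fd\mu_g.
\end{equation*}
Hence $X=\nabla f$.
\end{proof}

\section{A \L ojasiewicz inequality}\label{sec-loj}

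Let $p_0=(g_0,f_0)$ be an asymptotically conical gradient expander, regarded as an admissible pair. Fix $m=10(n+6)$ and $k=m+n+2$.

By (H1), (H3) and the Neumann series for $(g_0+h)^{-1}$, the maps sending $\xi=(h,u)$ to $S(p_0+\xi)$, $\cE(p_0+\xi)$ and $\cR(h)$ are real analytic from a small ball of $H^m$ to $H^{m-2}$. Formula \eqref{eq-W} with $p=p_0$ therefore extends $\cW$ to a real analytic function on this ball. Its differential is $\alpha$, by density of compactly supported tensors.

\subsection{Fixing the gauge}
For a metric $g$, a vector field $V$ and a map $F:M\to M$, put
\begin{equation*}
\cT_{g,V}(F):=\Delta_{g,g_0}F+dF(V)-X_0\circ F.
\end{equation*}
If $F$ is a diffeomorphism, then
\begin{equation}\label{eq-T}
\cT_{g,V}(F)=\big(F_*V-X_0-B(F_*g)\big)\circ F.
\end{equation}
We write $\exp Y$ for the map $x\mapsto\exp^{g_0}_xY(x)$, and $\zeta=(g-g_0,V-X_0)$.

\begin{lemma}\label{lem-gauge}
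\begin{enumerate}
\item[(i)] If $\|\zeta\|_{k+1}$ is small, then $\cT_{g,V}(\exp Y)=0$ has a solution with $\|Y\|_{k+2}\leq C\|\zeta\|_{k+1}$.
\item[(ii)] Let $\zeta(\tau)$ be continuous in $H^{k+1}$, with $\|\zeta\|_{k+1}=O(e^{2\delta\tau})$ for some $\delta>0$. Then $\partial_\tau F=\cT_{g,V}(F)$ has a solution $F=\exp Y$ on some interval $(-\infty,\tau_0]$, with $\|Y\|_{k+1}=O(e^{\delta\tau})$. Two solutions with $\|Y\|_{k+2}=O(e^{2\delta\tau})$ agree near $-\infty$.
\item[(iii)] If $\|Y\|_{k+1}+\|\xi\|_k$ is small, then $F=\exp Y$ is a diffeomorphism, and $p=p_0+\xi$ satisfies
\begin{equation*}
\|F_*p-p_0\|_{m+1}\leq C(\|Y\|_{k+1}+\|\xi\|_k),\qquad\cW(F_*p)=\cW(p).
\end{equation*}
\end{enumerate}
\end{lemma}
\begin{proof}
At $\zeta=0$ and $Y=0$, the linearization of $\cT$ in $Y$ is $\Delta Y+\Ric(Y)+[X_0,Y]=\cA Y$. After applying the inverse of the fibre derivative of $\exp$, the parabolic equation reads
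\begin{equation*}
\partial_\tau Y=\cA Y+\Phi(Y),\qquad\Phi(Y)=\ell(\zeta,\nabla\zeta)+(g^{-1}-g_0^{-1})\ast\nabla^2Y+b(Y,\nabla Y,\zeta,\nabla\zeta).
\end{equation*}
Here $\ell$ is linear with parallel coefficients and $b$ is as in (H3). Indeed, $g_0$ has bounded geometry and the only unbounded coefficient is $X_0$. So $\|\Phi(0)\|_k\leq C\|\zeta\|_{k+1}$ and
\begin{equation*}
\|\Phi(Y)-\Phi(Y')\|_k\leq C\big(\|Y\|_{k+1}+\|Y'\|_{k+1}+\|\zeta\|_{k+1}\big)\|Y-Y'\|_{k+2}.
\end{equation*}
Since $\cA:H^{k+2}\to H^k$ is invertible, (i) follows from the contraction principle.

For (ii), let $Y(\tau)=\int_{-\infty}^\tau e^{(\tau-s)\cA}\phi(s)\,ds$. Testing the equation against $e^{-2\delta\tau}(-\cA)^{k+1}Y$ and using (H2) gives
\begin{equation*}
\sup_{\tau\leq\tau_0}e^{-2\delta\tau}\|Y\|_{k+1}^2+\int_{-\infty}^{\tau_0}e^{-2\delta\tau}\|Y\|_{k+2}^2\,d\tau\leq C\int_{-\infty}^{\tau_0}e^{-2\delta\tau}\|\phi\|_k^2\,d\tau,
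\end{equation*}
with $C$ independent of $\tau_0$. For $\tau_0$ very negative, solving with $\phi=\Phi(Y)$ is thus a contraction of the unit ball for the norm on the left. Both solutions in the uniqueness statement lie in this ball once $\tau_0$ is negative enough.

For (iii), Sobolev embedding shows that $F$ is a diffeomorphism, that $F^{\pm1}$ have bounded derivatives up to order $m+2$, and that $|f_0\circ F-f_0|\leq C$. So $F_*$ is bounded on $H^{m+1}$. By (H1) and (H3), $\|F^*p_0-p_0\|_k\leq C\|Y\|_{k+1}$. The estimate follows from $F_*p-p_0=F_*(\xi+p_0-F^*p_0)$. If $Y$ and $\xi$ are smooth and compactly supported, the invariance of $\cW$ is a change of variables in $\int\Omega$. In general we approximate $Y$ and $\xi$ by such tensors. The corresponding pairs $F_*p$ converge in $H^m$, because $H^{m+1}\subset H^m$ is compact.
\end{proof}

\subsection{The inequality}
\begin{prop}\label{prop-loj}
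There are $\theta\in(0,\frac12]$ and $C,\eta>0$ such that every admissible pair $p$ with $\cE(p)=0$ and $\|p-p_0\|_{k+2}\leq\eta$ satisfies
\begin{equation*}
|\cW(p)-\cW(p_0)|^{1-\theta}\leq C\sigma(p).
\end{equation*}
If $g_0$ is nondegenerate, one can take $\theta=\frac12$.
\end{prop}
\begin{proof}
Apply Lemma \ref{lem-gauge}(i) with $V=\nabla f$, and replace $p$ by $F_*p$. This changes neither $\cW$ nor $\sigma$, and it preserves $\cE=0$. Now $p=p_0+\xi$, where $\xi=(h,u)$ is small in $H^m$, and $\nabla f=X_0+B(g)$ by \eqref{eq-T}. Hence $\cR(h)=-2S(p)$.

Let $\pi_0$ be the orthogonal projection onto $\ker L$, and consider the analytic map
\begin{equation*}
\cN(h,u):=\big(\cR(h)+\pi_0h,\ \cE(g_0+h,f_0+u)\big).
\end{equation*}
Its differential at $0$ is triangular, with diagonal entries $L+\pi_0$ and $2\cA$. It is therefore invertible, both from $H^m$ to $H^{m-2}$ and from $H^2$ to $H^0$. For small $z\in\ker L$ define $\Psi(z)=\cN^{-1}(z,0)\in H^m$ and $w(z)=\cW(p_0+\Psi(z))$. The function $w$ is real analytic on a finite dimensional space. The classical \L ojasiewicz inequality gives
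\begin{equation}\label{eq-finite}
|w(z)-w(0)|^{1-\theta}\leq C|\nabla w(z)|
\end{equation}
near $0$, for some $\theta\in(0,\frac12]$. If $\ker L=\{0\}$, this is trivially true with $\theta=\frac12$.

The $2$-jet of an element of $H^m$ is bounded pointwise by $Ce^{-2f_0/5}$ times its norm. Together with (H1), this gives, for $\xi_1,\xi_2$ in a small ball of $H^m$,
\begin{equation*}
\begin{split}
\|\cN(\xi_1)-\cN(\xi_2)-D\cN(0)(\xi_1-\xi_2)\|_0&\leq C(\|\xi_1\|_m+\|\xi_2\|_m)\|\xi_1-\xi_2\|_2,\\
\|(S,\cE)(p_0+\xi_1)-(S,\cE)(p_0+\xi_2)\|_0&\leq C\|\xi_1-\xi_2\|_2.
\end{split}
\end{equation*}
Take $z=\pi_0h$. Then $\cN(\xi)-\cN(\Psi(z))=(-2S(p),0)$, so the first estimate gives $\|\xi-\Psi(z)\|_2\leq C\sigma(p)$. By the second, $\|(S,\cE)\|_0\leq C\sigma(p)$ on the whole segment from $p$ to $p_0+\Psi(z)$. Since $d\cW=\alpha$, we obtain
\begin{equation*}
|\cW(p)-w(z)|\leq C\sigma(p)^2,\qquad|\nabla w(z)|\leq C\sigma(p).
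\end{equation*}
Combine these with \eqref{eq-finite} and $w(0)=\cW(p_0)$.
\end{proof}

\section{Convergence of the solutions at the initial time}\label{sec-conv}

A \emph{modified flow} of a conical flow is a family $\tilde p(\tau)=(\tilde g,\tilde f)=\Theta_\tau^*(\hat g(\tau),f(\tau))$, where the diffeomorphisms $\Theta_\tau$ solve $\partial_\tau\Theta=\nabla f\circ\Theta$. They exist because $\nabla f$ grows linearly. Any two modified flows differ by a fixed diffeomorphism, and $\partial_\tau\tilde g=-2S(\tilde p)$.

\begin{prop}\label{prop-conv}
As $\tau\to-\infty$, a modified flow converges uniformly with all derivatives to a gradient expander $p_0$ asymptotic to $\cC$. Every limit in Lemma \ref{lem-cpt} along a sequence $\tau_i\to-\infty$ is isometric to $p_0$. Consider the condition
\begin{equation}\label{eq-fast}
\cW(\tau)-\cW(-\infty)=O(e^{\delta\tau})\quad\text{for some }\delta>0.
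\end{equation}
It holds if $g_0$ is nondegenerate. It implies that, for some $\delta'>0$, $\|\tilde p(\tau)-p_0\|_j=O(e^{\delta'\tau})$ for all $j$.
\end{prop}
\begin{proof}
\emph{Step 1.} By Proposition \ref{prop-mono}, $\sigma^2$ is integrable and Lipschitz, so $\sigma\to0$ as $\tau\to-\infty$. Every limit in Lemma \ref{lem-cpt} along $\tau_i\to-\infty$ thus satisfies $S=0$ and $\cE=0$. By \eqref{eq-shi}, it is a gradient expander asymptotic to $\cC$. Its entropy is $\cW(-\infty)$.

\emph{Step 2.} Let $\omega=\cW(\tau)-\cW(-\infty)\geq0$. We claim that there are $\theta\in(0,\frac12]$, $C$ and $\tau_0$ such that
\begin{equation}\label{eq-lojflow}
\omega^{1-\theta}\leq C\sigma\qquad\text{for }\tau\leq\tau_0.
\end{equation}
Otherwise there are $\tau_i\to-\infty$ with $\omega(\tau_i)^{1-1/i}>i\,\sigma(\tau_i)$. A subsequence of these slices converges in $\cG$, hence in $H^{k+2}$, to a gradient expander. This contradicts Proposition \ref{prop-loj} at the limit.

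If $\omega$ vanishes at some time, then $\sigma=0$ at all earlier times. If it does not, \eqref{eq-lojflow} gives
\begin{equation*}
\frac d{d\tau}\omega^{\theta/2}=\theta\,\omega^{\theta/2-1}\sigma^2\geq c\,\sigma^{\kappa_0},\qquad\kappa_0:=2-\frac{1-\theta/2}{1-\theta}\in(0,1).
\end{equation*}
In both cases $\int_{-\infty}^{\tau_0}\sigma^{\kappa_0}\,d\tau<\infty$.

\emph{Step 3.} The function $\partial_\tau\tilde f=\Theta_\tau^*(\partial_\tau f+|\nabla f|^2)$ is bounded by Proposition \ref{prop-mono}. It solves \eqref{eq-fdot} with $\partial_\tau\tilde g=-2S$. The operator $D_g\cE$ has order two and polynomially growing coefficients. On each slice, $f-r^2/4$ is uniformly bounded and $S$ is uniformly bounded in $\cG$. So \eqref{eq-interp} and Lemma \ref{lem-lin} give
\begin{equation}\label{eq-speed}
|\nabla^j\partial_\tau\tilde g|+|\nabla^j\partial_\tau\tilde f|\leq C\sigma^\kappa e^{-\gamma\tilde f}\qquad\text{for }0<\kappa<1-\gamma,
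\end{equation}
where norms and derivatives are those of $\tilde g(\tau)$. Take $\gamma=0$ and $\kappa=\kappa_0$. The right-hand side is then integrable in time, so $\tilde p(\tau)$ converges uniformly with all derivatives to a pair $p_0$. At a fixed point of $M$, $\tilde f$ stays bounded, and hence so does the radial function of the slice. Therefore $p_0$ is isometric to each limit of Step 1.

\emph{Step 4.} If $g_0$ is nondegenerate, then so are all the limits of Step 1. The argument of Step 2 then gives \eqref{eq-lojflow} with $\theta=\frac12$. So $\omega'\geq c\,\omega$, which implies \eqref{eq-fast}.

Finally, assume \eqref{eq-fast}. Then $\int_{\tau-1}^\tau\sigma^2=O(e^{\delta\tau})$, and $\sigma^4=O(e^{\delta\tau})$ because $\sigma^2$ is Lipschitz. As $\tilde f-f_0$ is bounded, integrating \eqref{eq-speed} with $\gamma=\frac34$ and $\kappa=\frac15$ gives the last assertion.
\end{proof}

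\begin{proof}[Proof of item \eqref{B2}, Theorem \ref{thm-B}]
The statement for $t\to0$ is contained in Proposition \ref{prop-conv}. For $t\to\infty$, repeat Steps 1 to 3 with $\omega=\cW(+\infty)-\cW(\tau)$.
\end{proof}

\begin{lemma}\label{lem-intrinsic}
Let $g$ and $g'$ be conical flows with non-flat tangent expanders. If $g'(t)=\varphi^*g(t)$ for all $t$, then $r'=r\circ\varphi$ and $f'(\tau)=f(\tau)\circ\varphi$.
\end{lemma}
\begin{proof}
For small $t$ there are points $x_t$ with $t|\Rm(g(t))|(x_t)\geq c>0$. By (C2), both $r(x_t)$ and $r'(\varphi^{-1}x_t)$ are $O(\sqrt t)$. By \eqref{eq-dist},
\begin{equation*}
r\circ\varphi=\lim_{t\to0}d_{g(t)}(x_t,\varphi(\cdot))=r'.
\end{equation*}
The potentials are determined by the flow and its radial function.
\end{proof}

\section{Proof of Theorem \ref{thm-A}}\label{sec-proofs}

\subsection{Geometry of the solutions}
\begin{lemma}\label{lem-ga}
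The flow $g_a$ is conical and $\sigma=O(e^{\lambda_+\tau})$. It has a modified flow of the form $\tilde p=F_\tau^*(G_a,f_{G_a})$, with $\Theta_\tau=\Xi_\tau^{-1}\circ F_\tau$, where:
\begin{enumerate}
\item[(i)] $f_{G_a}$ is the only solution of $\cE(G_a,\cdot)=0$ in $f_0+\cG$;
\item[(ii)] $F$ solves $\partial_\tau F=\cT_{\tilde g,\nabla\tilde f}(F)$;
\item[(iii)] near $-\infty$ one has $F=\exp Y$, and $Y$ and $\tilde p-p_0$ are $O(e^{\lambda_+\tau})$ in $\cG$.
\end{enumerate}
In particular, the tangent expander of $g_a$ is $g_0$.
\end{lemma}
\begin{proof}
Write $G=G_a$. By Lemma \ref{lem-sol}, $g_0(t)$ is conical, with radial function $r$. Put $q_0=t\varphi_t^*f_0$. By \eqref{eq-f0}, we have $|q_0-r^2/4|\leq Ct$, $|\partial_tq_0|\leq C$ and $|\nabla q_0|^2\leq q_0\simeq t+r^2$.

Write $\Xi_{\log t}=\varphi_t\circ\psi_t$ and $\bar g(t)=t\varphi_t^*G(\log t)$. Then $g_a(t)=\psi_t^*\bar g(t)$, and $\psi_t$ is the flow of $-B_t$, where $B_t=t^{-1}\varphi_t^*B(G(\log t))$. Theorem \ref{thm-dos} gives, with respect to $g_0(t)$,
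\begin{equation*}
|\nabla^j(\bar g(t)-g_0(t))|+\sqrt t\,|\nabla^jB_t|\leq C_jt^{-j/2}e^{-r^2/8t}.
\end{equation*}
It follows that $|\partial_t(q_0\circ\psi_t)|\leq C$. So there is a continuous proper function $r_a\geq0$ with
\begin{equation}\label{eq-ra}
|q_0(t)\circ\psi_t-r_a^2/4|\leq Ct.
\end{equation}
On $\{r>0\}$, the field $B_t$ and the metric $\bar g(t)$ extend smoothly to $t=0$, with $\bar g(0)=g_c$. By \eqref{eq-ra}, the trajectories starting in $\{r_a>0\}$ stay in compact subsets of $\{r>0\}$ as $t\to0$. Hence $\psi_t$ converges locally smoothly to a diffeomorphism $\psi_0:\{r_a>0\}\to\{r>0\}$, whose inverse is the forward flow from $t=0$. Since $r_a=r\circ\psi_0$, this proves (C1). Conditions (C2) and (C3) follow from those for $g_0(t)$, the estimate on $\bar g(t)$, and \eqref{eq-ra}.

Let $f_G=f(\tau)\circ\Xi_\tau^{-1}$. By \eqref{eq-ra} and Lemma \ref{lem-q}, $f_G-f_0$ is uniformly bounded. The Hessians of both functions are bounded with all derivatives, so all derivatives of $f_G-f_0$ are bounded too. We have $\cE(G,f_G)=0$, and $\cE(G,f_0)=O(e^{\lambda_+\tau})$ in $\cG$. By \eqref{eq-diff} and Lemma \ref{lem-lin}, $f_G-f_0=O(e^{\lambda_+\tau})$ in $\cG$, and (i) holds. The same bound follows for $S(G,f_G)$ and for
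\begin{equation*}
Z:=\nabla^Gf_G-X_0-B(G).
\end{equation*}
Since this bound is integrable in time, $Z$ has a flow $F_\tau$ with $F_{-\infty}=\Id$. Integrating the flow equation and its spatial derivatives from $-\infty$ gives (iii). The map $\Theta_\tau=\Xi_\tau^{-1}\circ F_\tau$ solves $\partial_\tau\Theta=\nabla f\circ\Theta$. By \eqref{eq-T}, assertion (ii) is the equation $\partial_\tau F=Z\circ F$.
\end{proof}

\subsection{Proof of item \eqref{A3}, Theorem \ref{thm-A}}
\begin{prop}\label{prop-class}
Let $g(t)$ be a conical flow with tangent expander $g_0$ which satisfies \eqref{eq-fast}. If $E_+=\{0\}$, it is isometric to $g_0(t)$. Otherwise, for each small $\lambda$, the flow $(\lambda^{-1}g(\lambda t))_{t\in(0,1]}$ is isometric to some $g_a$.
\end{prop}
\begin{proof}
Choose a modified flow which converges to $p_0$. It solves $\partial_\tau\tilde g=-2\Ric-\tilde g+\Li_V\tilde g$ with $V=\nabla\tilde f$. By Proposition \ref{prop-conv}, Lemma \ref{lem-gauge}(ii) applies to $(\tilde g,V)$ and gives maps $F_\tau$. Put $G=F_*\tilde g=g_0+h$. By \eqref{eq-T},
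\begin{equation*}
\partial_\tau G=-2\Ric(G)-G+\Li_{F_*V}G-\Li_{F_*V-X_0-B(G)}G=\cR(h).
\end{equation*}
By Lemma \ref{lem-gauge}(iii), $\|h\|_m=O(e^{\delta\tau})$ on $(-\infty,\tau_0]$ for some $\delta>0$. In particular $\|Q(h)\|_0\leq Ce^{\delta\tau}\|h\|_1$.

Let $\pi_-=\Id-\pi_+$. The norm of $e^{sL}\pi_-:H^0\to H^1$ is at most $C(1+s^{-1/2})$, and $h\to0$ at $-\infty$. Duhamel's formula therefore gives
\begin{equation*}
\begin{split}
\pi_-h(\tau)&=\int_{-\infty}^\tau e^{(\tau-s)L}\pi_-Q(h(s))\,ds,\\
\pi_+h(\tau)&=e^{(\tau-\tau_0)L}\pi_+h(\tau_0)-\int_\tau^{\tau_0}e^{(\tau-s)L}\pi_+Q(h(s))\,ds.
\end{split}
\end{equation*}
If $E_+=\{0\}$, then $\mu(\tau):=\sup_{s\leq\tau}\|h(s)\|_1$ satisfies $\mu(\tau)\leq Ce^{\delta\tau}\mu(\tau)$. So $h=0$ near $-\infty$, and we conclude by uniqueness for the Ricci flow.

Assume $E_+\neq\{0\}$. If $\|h\|_1=O(e^{\beta\tau})$ with $\beta>0$, the two formulas give $\|h\|_1=O(e^{\beta'\tau})$ for all $\beta'<\min\{\beta+\delta,\lambda_+\}$. By iteration, this holds for all $\beta'<\lambda_+$. Interpolating by means of (H2),
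\begin{equation*}
\|h\|_{n+6}\leq C\|h\|_0^{9/10}\|h\|_m^{1/10}=O\big(e^{\frac45\lambda_+\tau}\big).
\end{equation*}
This controls four spatial derivatives of $h$ pointwise. The tensor $t\varphi_t^*h(\log t)$ solves the Ricci--DeTurck equation with background $g_0(t)$, so its parabolic $C^{2,1/2}$ norm is controlled as well. Since $\frac45\lambda_+>\delta_0$, we get $\|h(\cdot+\log\lambda)\|_X\to0$ as $\lambda\to0$.

For small $\lambda$, the uniqueness in Theorem \ref{thm-dos} gives $h(\cdot+\log\lambda)=h_a$, with $a=\pi_+h(\log\lambda)$. Thus $\lambda^{-1}g(\lambda)$ is isometric to $g_a(1)$. Backward uniqueness completes the proof.
\end{proof}

Proposition \ref{prop-class} shows that (b) implies (a) in item \eqref{A3}. The converse follows from Lemmas \ref{lem-intrinsic} and \ref{lem-ga}, as an unstable expander is not flat. If $g_0$ is nondegenerate, (b) holds by Proposition \ref{prop-conv}. \qed

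\subsection{Proof of item \eqref{A2}, Theorem \ref{thm-A}}
An isometry $\varphi$ of $g_0$ preserves $f_0$, by Section \ref{sec-ac}. It therefore preserves $\cR$, $\pi_+$ and $\|\cdot\|_X$. If $b=\varphi^*a$, Theorem \ref{thm-dos} gives $h_b=\varphi^*h_a$, and then $g_b(t)=\varphi^*g_a(t)$ for all $t$.

Conversely, assume $g_b(1)=\varphi^*g_a(1)$. By backward uniqueness, $g_b(t)=\varphi^*g_a(t)$ for all $t$. By Lemma \ref{lem-intrinsic}, $\varphi$ matches the potentials. Use superscripts $a,b$ for the objects of Lemma \ref{lem-ga}. The maps $\varphi\circ\Theta^b_\tau$ and $\Theta^a_\tau$ solve the same ordinary differential equation. So there is a fixed diffeomorphism $\phi$ with
\begin{equation}\label{eq-phi}
\varphi\circ\Theta^b_\tau=\Theta^a_\tau\circ\phi,\qquad\tilde p^{\,b}(\tau)=\phi^*\tilde p^{\,a}(\tau).
\end{equation}
Letting $\tau\to-\infty$ gives $\phi^*p_0=p_0$.

Consequently $F^b$ and $\phi^{-1}\circ F^a\circ\phi$ both solve the equation of Lemma \ref{lem-gauge}(ii) with data $(\tilde g^b,\nabla\tilde f^b)$. They have the required decay by Lemma \ref{lem-ga}(iii), so they agree near $-\infty$. Hence $h_b=\phi^*h_a$ near $-\infty$. By forward uniqueness for the Ricci--DeTurck flow with bounded derivatives, this holds for all $\tau\leq0$. In particular $b=\phi^*a$.

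By Lemma \ref{lem-ga}(i), $F^b$ and $\phi^{-1}\circ F^a\circ\phi$ are now flows of the same vector field, so they agree at $\tau=0$. Since $\Theta_0=F_0$, \eqref{eq-phi} reads $\varphi\circ\phi^{-1}\circ F^a_0\circ\phi=F^a_0\circ\phi$. Thus $\varphi=\phi$. \qed

\subsection{Non self-similarity of the solutions}
\begin{proof}[Proof of item \eqref{B3}, Theorem \ref{thm-B}]
If the tangent expander $g_0$ is flat, then $L<0$, and Propositions \ref{prop-conv} and \ref{prop-class} give the conclusion. So assume that it is not flat. Then $t\sup|\Rm(g(t))|\geq c_0>0$ for small $t$.

Suppose that some $g(t_1)$ is homothetic to an expander. Its Ricci curvature decays quadratically, so the soliton vector field grows at most linearly by \cite[Proposition E.1]{DOS}, and is complete. By backward uniqueness the flow is self-similar just before $t_1$. It is therefore enough to treat the case $g(t_2)=c\,\varphi^*g(t_1)$ with $t_2<t_1$.

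By backward uniqueness, $g(t_2+cs)=c\,\varphi^*g(t_1+s)$ for $s\leq0$, as long as both sides are defined. The curvatures of the two sides blow up at the same value of $s$, so $t_2=ct_1$. Hence $c<1$ and $g(ct)=c\,\varphi^*g(t)$ for $t\leq t_1$. The slices at the times $c^jt_1$, $j\geq0$, are thus all isometric. Base them at corresponding points where the curvature does not vanish. By (C2), the radial function of the slice is bounded at these points. So the pointed slices subconverge to $g_0$, and $t_1^{-1}g(t_1)$ is isometric to $g_0$. We conclude by forward and backward uniqueness.
\end{proof}

\begin{proof}[Proof of item \eqref{A1}, Theorem \ref{thm-A}]
Suppose that one of the two assertions fails for $g_a$. By Lemma \ref{lem-ga} and item \eqref{B3} of Theorem \ref{thm-B}, $g_a(1)$ is isometric to $g_0$. Item \eqref{A2} of Theorem \ref{thm-A}, applied with $b=0$, gives $a=0$.
\end{proof}

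If $(M,g_a(1),X_1)$ is an expander, we thus have $g_a(1)=g_0$, and $X_1-X_0$ is a Killing field. Its flow preserves $f_0$, so it is orthogonal to $X_0$. This is the full statement conjectured in \cite{DOS}.

\begin{proof}[Proof of Corollary \ref{cor-C}]
If the expander is unstable, apply item \eqref{A1} of Theorem \ref{thm-A}. If it is not, Propositions \ref{prop-conv} and \ref{prop-class} show that every conical flow with this tangent expander is self-similar.
\end{proof}

\begin{thebibliography}{CMZ}

\bibitem[BC]{BC} R.~H.~Bamler and E.~Chen, \emph{Degree theory for 4-dimensional asymptotically conical gradient expanding solitons}, arXiv:2305.03154.

\bibitem[BW]{BW} J.~Bernstein and L.~Wang, \emph{Relative expander entropy in the presence of a two-sided obstacle and applications}, arXiv:1906.07863.

\bibitem[CLP]{CLP} P.-Y.~Chan, M.-C.~Lee and L.~T.~Peachey, \emph{Expanding Ricci solitons coming out of weakly PIC1 metric cones}, arXiv:2404.12755.

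\bibitem[CMZ]{CMZ} P.-Y.~Chan, Z.~Ma and Y.~Zhang, \emph{On Ricci flows with closed and smooth tangent flows}, Calc. Var. Partial Differential Equations \textbf{63} (2024).

\bibitem[CZ]{CZ} B.-L.~Chen and X.-P.~Zhu, \emph{Uniqueness of the Ricci flow on complete noncompact manifolds}, J. Differential Geom. \textbf{74} (2006), 119--154.

\bibitem[Ch]{Ch} L.~Chen, \emph{On the existence and uniqueness of ancient rescaled mean curvature flows}, arXiv:2212.10798.

\bibitem[CL]{CL} K.~Choi and Y.~Lai, \emph{Convergence of Ricci flow and long-time existence of harmonic map heat flow}, arXiv:2504.02804.

\bibitem[CDS]{CDS} R.~J.~Conlon, A.~Deruelle and S.~Sun, \emph{Classification results for expanding and shrinking gradient K\"ahler--Ricci solitons}, Geom. Topol. \textbf{28} (2024), 267--351.

\bibitem[De]{Der} A.~Deruelle, \emph{Smoothing out positively curved metric cones by Ricci expanders}, Geom. Funct. Anal. \textbf{26} (2016), 188--249.

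\bibitem[DOS]{DOS} A.~Deruelle, T.~Ozuch and F.~Schulze, \emph{Non self-similar solutions to the Ricci flow coming out of metric cones}, arXiv:2611.16976.

\bibitem[DS]{DS} A.~Deruelle and F.~Schulze, \emph{A relative entropy and a unique continuation result for Ricci expanders}, arXiv:2101.02638.

\bibitem[DSS]{DSS} A.~Deruelle, F.~Schulze and M.~Simon, \emph{On the Hamilton--Lott conjecture in higher dimensions}, arXiv:2403.00708.

\bibitem[FIN]{FIN} M.~Feldman, T.~Ilmanen and L.~Ni, \emph{Entropy and reduced distance for Ricci expanders}, J. Geom. Anal. \textbf{15} (2005), 49--62.

\bibitem[Ko1]{Ko1} B.~Kotschwar, \emph{Backwards uniqueness for the Ricci flow}, Int. Math. Res. Not. (2010), 4064--4097.

\bibitem[Ko2]{Ko2} B.~Kotschwar, \emph{An energy approach to the problem of uniqueness for the Ricci flow}, Comm. Anal. Geom. \textbf{22} (2014), 149--176.

\bibitem[Li]{Li} Y.~Li, \emph{Parametrization of ancient Ricci flows with smooth compact tangent shrinkers}, arXiv:2610.30939.

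\bibitem[MT]{MT} J.~Morgan and G.~Tian, \emph{Ricci flow and the Poincar\'e conjecture}, Clay Mathematics Monographs 3, Amer. Math. Soc., 2007.

\bibitem[Pe]{Pe} G.~Perelman, \emph{The entropy formula for the Ricci flow and its geometric applications}, arXiv:math/0211159.

\bibitem[SS]{SS} F.~Schulze and M.~Simon, \emph{Expanding solitons with non-negative curvature operator coming out of cones}, arXiv:1008.1408.

\bibitem[Si]{Si} L.~Simon, \emph{Asymptotics for a class of non-linear evolution equations, with applications to geometric problems}, Ann. of Math. \textbf{118} (1983), 525--571.

\bibitem[SW]{SW} S.~Sun and Y.~Wang, \emph{On the K\"ahler--Ricci flow near a K\"ahler--Einstein metric}, J. Reine Angew. Math. \textbf{699} (2015), 143--158.

\end{thebibliography}
\end{document}
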